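# The union bound is sharp for every log-concave vector

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a universal factor, the expected supremum of any family of linear forms of a log-concave random vector. It equals the best bound obtainable from a union bound followed by taking a convex hull. This extends the convex-hull form of Talagrand's majorizing measure theorem, and the Bednorz–Latała theorem on Bernoulli processes, to all log-concave measures. We deduce that, for a symmetric log-concave majorant, domination of one-dimensional moments implies domination in the convex order. We also prove the generalized dual Sudakov conjecture.

## 1. Introduction

Klartag and Kozma [11] bounded the isotropic constant of Gaussian random polytopes by union bounds. They asked why such crude upper and lower estimates match, and attributed it to approximate independence. Their target, the hyperplane conjecture, is now a theorem [12], as is the KLS conjecture (see [4]). We show that, for suprema of linear forms, union bounds are sharp under log-concavity alone.

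Throughout, $c,C$ are positive universal constants. For a random vector $X$ in $\mathbb R^n$, put $|u|_p=(\mathbb E|\langle u,X\rangle|^p)^{1/p}$. Let $\mathcal Z_p$ be the convex body with support function $|\cdot|_p$.

If $T\subset\overline{\rm conv}\{\pm s_j:j\ge1\}$, then Markov's inequality and a union bound give
$$\mathbb E\sup_{t\in T}|\langle t,X\rangle|\le C\sup_j|s_j|_{\log(j+2)}.\tag{1}$$
This holds for every random vector. Our main theorem reverses it.

**Theorem 1.** Let $X$ be centered, with a log-concave density on $\mathbb R^n$. For every bounded $T\subset\mathbb R^n$ there are vectors $s_1,s_2,\dots$ such that
$$T\subset\overline{\rm conv}\{\pm s_j\},\qquad \sup_j|s_j|_{\log(j+2)}\le C\,\mathbb E\sup_{t\in T}|\langle t,X\rangle|.$$

**Theorem 2.** Let $X$ have an even log-concave density. Let $Y$ be any centered random vector with $\mathbb E|\langle u,Y\rangle|^p\le\mathbb E|\langle u,X\rangle|^p$ for all $u$ and all $p\ge1$. Then $\mathbb E\Phi(Y)\le\mathbb E\Phi(CX)$ for every convex $\Phi:\mathbb R^n\to\mathbb R$.

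**Theorem 3.** Let $X$ have an even log-concave density, let $K$ be a symmetric convex body, and let $p\ge1$. If $\mathbb P(X\in K)\ge e^{-p}$, then $\mathcal Z_p$ can be covered by $e^{Cp}$ translates of $CK$.

### Previous results

For Gaussian vectors, Theorem 1 is due to Talagrand [21]. Suprema were characterized for further product measures by Talagrand [22] and Latała [13], and for random signs by Bednorz and Latała [1]. Hu, Wang and Wu [9] recently treated all independent coordinates with log-concave tails. Latała [14] connected the convex-hull property with Oleszkiewicz's question of whether weak domination implies strong domination. For the Gaussian case of Theorem 2, see van Handel [8].

Without independence, the strongest dimension-free results I know are Sudakov minoration for unconditional log-concave vectors [2] and Zhang's proof [23] of Latała's conjecture on weak and strong moments. Neither determines the expected supremum.

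By Markov's inequality, Theorem 3 contains the generalized dual Sudakov conjecture stated by Mendelson, Milman and Paouris [18]. They proved it for ellipsoids, for $p\ge n$, and for cubes up to logarithmic factors. I do not prove the primal Sudakov conjecture of [18].

### Two consequences

If $X$ is uniform on the cube, then $|u|_p\asymp\inf\{\|a\|_1+\sqrt p\,\|g\|_2:u=a+g\}$ by [7]. Splitting each $s_j$ in this way recovers the Bednorz–Latała theorem, which our proof does not use.

The $k$-th intrinsic volume $\mathsf V_k$ of a convex hull is a convex function of each generating point. Hence, under the hypotheses of Theorem 2, independent copies satisfy
$$\mathbb E\,\mathsf V_k({\rm conv}\{Y_1,\dots,Y_N\})\le C^k\,\mathbb E\,\mathsf V_k({\rm conv}\{X_1,\dots,X_N\})\qquad\text{for all }k,N.$$

### Method

The central step is Theorem 9. Roughly, a distribution that costs relative entropy $p$ can be symmetrized and moved to any point of $c\mathcal Z_p$. The new cost is at most $Cp$, and only a constant factor is lost in the convex order.

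The analytic input is the moment-coordinate argument from OpenAI's proof of the logarithmic Brunn–Minkowski inequality [19]. See [16] for a centered version of that inequality. Section 3 follows the method of [19] and gives the full computation, so that no proof here depends on a preprint.

## 2. Preliminaries

We use two standard facts about a symmetric log-concave $X$. For a seminorm $N$ and $q\ge p\ge1$,
$$\|N(X)\|_{L^q}\le C\frac qp\|N(X)\|_{L^p},\qquad \mathbb P(\langle u,X\rangle\ge c|u|_p)\ge e^{-p}.\tag{2}$$

Call a probability measure $\mu=e^{-V}dx$ *regular* if its density is a Schwartz function and $\varepsilon I\le D^2V\le\varepsilon^{-1}I$ for some $\varepsilon>0$. Convolutions and invertible linear maps preserve regularity. Every even log-concave density is a limit of even regular ones, in total variation and in all moments: convolve with a narrow Gaussian, then multiply by a wide one.

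We write $h$ for differential entropy, $I$ for mutual information, and $D(\xi)$ for the relative entropy of the law of $\xi$ with respect to $\mu$. The symbol $\xi|U$ denotes a conditional law. Thus
$$\mathbb E D(\xi|U)=D(\xi)+I(\xi;U).\tag{3}$$
For a strongly log-concave reference measure, sublevel sets of relative entropy are compact in the Wasserstein metric $W_1$.

We also use McCann's theorem [17]: under the optimal quadratic coupling,
$$h((1-\lambda)\xi_0+\lambda\xi_1)\ge(1-\lambda)h(\xi_0)+\lambda h(\xi_1).$$
Whenever a law is chosen depending on a parameter, the conditions on it are Borel, and we take a measurable selection.

For an integrable $\xi$ and a finitely supported probability measure $\pi$ on $\mathbb R^n$, define the *width*
$$w_\xi(\pi)=\max\{\mathbb E\langle t,\xi-\mathbb E\xi\rangle:\ t\sim\pi\text{ is coupled with }\xi\}.$$
It is nonnegative and $W_1$-continuous in $\xi$. Gluing and conditioning couplings gives the following properties.

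* **(W1)** For $a\ge0$ we have $w_{a\xi}=aw_\xi$. Also $w_{\xi+\eta}\le w_\xi+w_\eta$, $\ w_{\mathbb E(\xi|U)}\le w_\xi$, and $w_{-\xi}(\pi)=w_\xi(-\pi)$, where $-\pi$ is the reflection of $\pi$.
* **(W2)** $\mathbb Ew_{\xi|U}(\pi)\le w_\xi(\pi)$.
* **(W3)** If $\mathbb E(\xi|U)=0$, then $w_\xi(\pi)=\sup\mathbb Ew_{\xi|U}(\pi_U)$, the supremum being over families with $\mathbb E\pi_U=\pi$.

The last property links widths to the convex order.

* **(W4)** For centered $\xi,\eta$, the following are equivalent: $w_\xi\le w_\eta$; $\ \mathbb E\Phi(\xi)\le\mathbb E\Phi(\eta)$ for all convex $\Phi$; some coupling has $\mathbb E(\eta|\xi)=\xi$.

The last two conditions are equivalent by Strassen's theorem [20], and they imply the first by (W1). Conversely, let $\Phi=\max_j(\langle t_j,\cdot\rangle-a_j)$, and let $\pi$ be the law of the maximizing slope at $\xi$. Then
$$\mathbb E\Phi(\xi)\le w_\xi(\pi)-\sum\pi_ja_j\le w_\eta(\pi)-\sum\pi_ja_j\le\mathbb E\Phi(\eta).$$
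By (W4), the condition $w_\xi\le w_\eta$ is preserved under mixtures of centered laws $\xi$.

## 3. A variance inequality

**Lemma 4.** Let $y$ be centered with density $e^{-V}$, where $V$ is smooth and $H=D^2V\ge\varepsilon I$. Let $U_1,\dots,U_N$ be smooth convex functions with bounded first and second derivatives, such that $\sum D^2U_i\le H$. For smooth Lipschitz $F$ and real $a_i$,
$${\rm dist}_{L^2}^2\Big(F+\sum a_iU_i,\ {\rm Aff}\Big)\le\mathbb E\langle H^{-1}\nabla F,\nabla F\rangle+\sum a_i^2\,\mathbb E\langle y,\nabla U_i\rangle,$$
where ${\rm Aff}$ is the space of affine functions.

*Proof.* **Moment coordinates.** We first find a smooth convex $\varphi$ with bounded Hessian such that $y=\nabla\varphi(z)$ is a diffeomorphism of $\mathbb R^n$ carrying $e^{-\varphi}dz$ to $e^{-V}dy$.

Restrict $e^{-V}$ to a ball of large radius $R$, normalize, and recenter. By [3, Theorem 1.1], this measure is the image of $e^{-\varphi_R}dz$ under $\nabla\varphi_R$, for a smooth convex $\varphi_R$. By [10, Proposition 3.1 and Remark 3.5], $D^2\varphi_R\le(4/\varepsilon)I$. Translate so that $\varphi_R$ is minimal at $0$. Convexity gives
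$$\varphi_R(x)-\varphi_R(0)\ge\langle\nabla\varphi_R(z),x\rangle_+-\langle\nabla\varphi_R(z),z\rangle.$$
Integrating against $e^{-\varphi_R(z)}dz$ bounds the left side below by $a\|x\|_2-n$, with $a>0$ independent of $R$. So a subsequence converges in $C^1_{\rm loc}$, with dominated densities, to a potential $\varphi$ with the required transport property.

A monotone transport between positive $C^{k,\alpha}_{\rm loc}$ densities on $\mathbb R^n$ is a $C^{k+1,\alpha}_{\rm loc}$ diffeomorphism [6]. Hence $\varphi$ is smooth.

Put $\tau=D^2\varphi$, $M=\tau^{-1}$ and $\partial_k=\partial/\partial z_k$. From now on $\nabla$ and $D^2$ refer to $y$, and repeated indices are summed. The adjoint of $\partial_k$ is $\partial_k^*=y_k-\partial_k$, and $\partial_a\partial_k^*=\partial_k^*\partial_a+\tau_{ak}$. The operator associated with the form $\mathbb E\langle\tau\nabla f,\nabla g\rangle$ is
$$\mathcal Af=\partial_k^*f_{y_k}=V_{y_k}\partial_kf-M_{ij}\partial_i\partial_jf.$$
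Differentiating $\log\det\tau=V(y)-\varphi$ twice in $z$ gives
$$\tau H\tau=\tau-Q-\mathcal A\tau,\qquad Q_{ab}={\rm tr}(M\,\partial_a\tau\,M\,\partial_b\tau).\tag{4}$$

**Test functions.** For $f\in C_c^\infty$, put
$$v=\nabla f,\quad P=D^2f,\quad B=\tau P\tau,\quad g=(\mathcal A-1)f,\quad W=\tau\nabla g,\quad u=\mathcal Ag.$$
The commutation rule gives
$$W_a=\partial_ag=\partial_k^*\partial_av_k,\qquad S_{ab}:=\partial_a\partial_bg=\partial_k^*\partial_a\partial_bv_k+B_{ab}.$$
Integrating by parts, for every smooth $G$,
$$\mathbb EuG=\mathbb E\langle W,\nabla G\rangle=\mathbb E\,{\rm tr}(BD^2G).\tag{5}$$

We claim that
$$\mathbb Eu^2\ge\mathbb E\langle HW,W\rangle+\mathbb E\,{\rm tr}(HBMB).\tag{6}$$
Since $u=\langle\nabla V,W\rangle-{\rm div}\,W$ and $D_yW=SM$, Bochner's identity reads
$$\mathbb Eu^2=\mathbb E\langle HW,W\rangle+\mathbb E\,{\rm tr}(SMSM).$$
Expanding ${\rm tr}\big(((S-B)M)^2\big)\ge0$ and using the formula for $S$, we get
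$$\mathbb E\,{\rm tr}(SMSM)\ge\mathbb E\,{\rm tr}(BP)+2\,\mathbb E\,\partial_kP_{ab}\,\partial_a\partial_bv_k.$$
Also ${\rm tr}(HBMB)={\rm tr}(\tau H\tau\cdot P\tau P)$. By (4), the left side of (6) minus the right side is therefore at least the expectation of
$$2\,\partial_kP_{ab}\,\partial_a\partial_bv_k+{\rm tr}(QP\tau P)+M_{ij}\,{\rm tr}\big(\partial_i\tau\,\partial_j(P\tau P)\big).$$

This expression is invariant under dual linear changes of $z$ and $y$. At a given point we may thus assume $\tau=I$ and $P={\rm diag}(P_a)$. Write $f_{abk}$ for third derivatives in $y$, and $\varphi_{abk}$ for third derivatives in $z$. The expression becomes
$$\sum_{a,b,k}\Big(2f_{abk}^2+f_{abk}\varphi_{abk}(2P_k+P_a+P_b)+\varphi_{abk}^2(P_a^2+P_aP_b)\Big).$$
Both tensors are symmetric, so this equals
$$2\sum_{a,b,k}\Big(f_{abk}+\tfrac12\varphi_{abk}(P_a+P_b)\Big)^2\ge0.$$
This proves (6).

**Density.** The Riemannian metric $M$ on $y$-space is complete, because $\tau$ is bounded. On a complete manifold, every power of the weighted Laplacian is essentially self-adjoint on $C_c^\infty$ [5]. So an $L^2$ function $G$ orthogonal to all the functions $u=\mathcal A(\mathcal A-1)f$ lies in the kernel of the self-adjoint operator $\mathcal A(\mathcal A-1)$.

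Approximate $G$ by $f_j\in C_c^\infty$ in the graph norm of $\mathcal A$. By (5),
$$\mathbb E\,{\rm tr}\big((\tau D^2f_j)^2\big)=\mathbb E\big[\mathcal Af_j\cdot(\mathcal A-1)f_j\big]\to0.$$
Hence $G$ is affine. The closure of the space of functions $u$ therefore contains ${\rm Aff}^\perp$.

**Conclusion.** We have $|{\rm tr}(BD^2U_i)|^2\le{\rm tr}(D^2U_i\,BMB)\,{\rm tr}(\tau D^2U_i)$. Integration by parts gives $\mathbb E\,{\rm tr}(\tau D^2U_i)=\mathbb E\langle y,\nabla U_i\rangle$. By (5),
$$\mathbb Eu\Big(F+\sum a_iU_i\Big)=\mathbb E\langle W,\nabla F\rangle+\sum a_i\,\mathbb E\,{\rm tr}(BD^2U_i).$$
By Cauchy–Schwarz and (6), the square of this is at most $\mathbb Eu^2$ times the right side of the lemma. Take the supremum over $u$. ∎

## 4. Geometric means of random vectors

Let $V(s,y)$ be smooth and jointly convex, with bounded Hessian and $D_y^2V\ge\varepsilon I$. For centered $\xi$, put $\mathcal E(s,\xi)=\mathbb EV(s,\xi)-h(\xi)$. Up to a constant depending on $s$, this is a relative entropy.

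**Proposition 5.** Let $\xi_0,\xi_1$ be centered with $\mathcal E(s_i,\xi_i)<\infty$. Let $0<\lambda<1$ and $s_\lambda=(1-\lambda)s_0+\lambda s_1$. There is a centered $\xi$ with
$$\mathcal E(s_\lambda,\xi)\le\bar e:=(1-\lambda)\mathcal E(s_0,\xi_0)+\lambda\mathcal E(s_1,\xi_1),\qquad w_\xi\le w_{\xi_0}^{1-\lambda}w_{\xi_1}^{\lambda}.$$

*Proof.* By compactness it suffices to treat finitely many laws $\pi_1,\dots,\pi_N$. We may assume that none is a point mass, so that the widths of $\xi_0,\xi_1$ are positive. We first show that
$$\Psi(s,u)=\inf_{\mathbb E\xi=0}\Big\{\mathcal E(s,\xi)+\sum_ie^{u_i}w_\xi(\pi_i)\Big\}$$
is jointly convex.

Write $\pi_i=\sum_j\pi_{ij}\delta_{t_{ij}}$ with all $\pi_{ij}>0$. By Kantorovich duality, $w_\xi(\pi_i)$ is the minimum of $\mathbb E\max_j(\langle t_{ij},\xi\rangle-\psi_{ij})$ subject to $\sum_j\pi_{ij}\psi_{ij}=0$. We keep $\psi$ in this subspace and replace the maximum by
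$$U_i(\psi,y)=\delta\log\sum_j\exp\big((\langle t_{ij},y\rangle-\psi_{ij})/\delta\big).$$
The error is uniformly $O(\delta)$. So it suffices to prove convexity of $\min_\psi G(s,\psi,u)$, where
$$G=\min_{\mathbb E\xi=0}\{\mathbb E\mathcal V(\xi)-h(\xi)\},\qquad\mathcal V=V+\sum_ie^{u_i}U_i.$$

The minimizing law is the unique centered measure with density proportional to $e^{\langle\theta,y\rangle-\mathcal V}$, and $G=\max_\theta\big(-\log\int e^{\langle\theta,y\rangle-\mathcal V}dy\big)$. Thus $G$ is $C^2$. Along a line with velocity $(\dot s,\dot\psi,a)$,
$$\ddot G=\mathbb E\ddot{\mathcal V}-{\rm dist}^2_{L^2}(\dot{\mathcal V},{\rm Aff}).$$
Let a prime denote differentiation in the direction $(\dot s,\dot\psi,0)$, and let $H=D_y^2\mathcal V$. Lemma 4 gives
$$\ddot G\ge\mathbb E\big(\mathcal V''-\langle H^{-1}\nabla\mathcal V',\nabla\mathcal V'\rangle\big)+\sum_ie^{u_i}\Big(2a_i\,\mathbb EU_i'+a_i^2\,\mathbb E(U_i-\langle y,\nabla U_i\rangle)\Big).\tag{7}$$

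The first integrand is a Schur complement of the Hessian of $\mathcal V$ in $(s,\psi,y)$, so it is nonnegative. It is positive when $\dot s=0$ and $\dot\psi\ne0$, because $D_y^2V>0$ and each $U_i$ has positive definite Hessian in its own $\psi$-variables. Hence $D_\psi^2G>0$. Also $\mathbb EU_i\ge\max_j(-\psi_{ij})$, so $G$ is coercive in $\psi$. The minimizing $\psi$ is therefore unique and $C^1$ in $(s,u)$.

Put $q_{ij}=-\partial U_i/\partial\psi_{ij}$; for each $i$ these form a probability vector. At the minimizing $\psi$ we have $\mathbb Eq_{ij}=\pi_{ij}$. Consequently $\mathbb EU_i'=0$, and
$$\mathbb E(U_i-\langle y,\nabla U_i\rangle)=\delta\,\mathbb E\sum_jq_{ij}\log\frac1{q_{ij}}-\sum_j\pi_{ij}\psi_{ij}\ge0.$$
By (7), the full Hessian of $G$ is positive semidefinite there. So is its Schur complement, which is the Hessian of $\min_\psi G$. Thus $\Psi$ is convex.

Now put $\bar w_i=w_{\xi_0}(\pi_i)^{1-\lambda}w_{\xi_1}(\pi_i)^\lambda$ and take any $\beta_i>0$. For $k=0,1$, define $u^{(k)}$ by $\exp u_i^{(k)}=\beta_i\bar w_i/w_{\xi_k}(\pi_i)$. Convexity between $(s_0,u^{(0)})$ and $(s_1,u^{(1)})$ gives
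$$\Psi(s_\lambda,\log\beta)\le\bar e+\sum\beta_i\bar w_i.\tag{8}$$

Consider the set of $(e,w)\in\mathbb R^{1+N}$ for which some centered $\xi$ has $\mathcal E(s_\lambda,\xi)\le e$ and $w_\xi(\pi_i)\le w_i$ for all $i$. It is closed, upward closed and bounded below. It is convex by McCann's theorem and (W1). If it missed $(\bar e,\bar w)$, a linear functional with strictly positive coefficients would strictly separate the two. This contradicts (8). ∎

**Corollary 6.** Let $\mu$ be regular.

(a) If $D(\xi_0),D(\xi_1)\le d$, there is $\xi$ with $D(\xi)\le d$ and $w_\xi\le\sqrt{w_{\xi_0}w_{\xi_1}}$.

(b) If $D(\eta)+I(\eta;U)\le d$, there is $\xi$ with $\mathbb E\xi=\mathbb E\eta$, $\ D(\xi)\le d$ and $w_\xi\le\mathbb Ew_{\eta|U}$.

*Proof.* For (a), apply Proposition 5 to $V(s+y)$, with $s_i=\mathbb E\xi_i$.

For (b), fix finitely many $\pi_i$. The attainable triples consisting of a mean, an upper bound for $D$, and upper bounds for these widths form a closed convex set, as above. By (3), averaging the triples of the laws $\eta|U$ gives the required triple. Conclude by compactness. ∎

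## 5. Moving and symmetrizing a distribution

Fix an integrable random vector $Z$ with a density. Define
$$\|\xi\|=\inf\{r>0:\ w_\xi\le rw_Z\text{ and }w_{-\xi}\le rw_Z\}.$$
This is a seminorm on random vectors, possibly infinite. It vanishes on constants and decreases under conditional expectation.

It also tends to zero as the essential supremum of $\|\xi\|_2$ does. Indeed, choose a bounded vector function $g$ with $\mathbb Eg(Z)=0$ and $\mathbb E\,Z\otimes g(Z)=I$. For small $x$, reweighting the law of $Z$ by $1+\langle x,g\rangle$ shifts its mean by $x$. Taking $x=\pm(\xi-\mathbb E\xi)$ gives the couplings required in (W4).

**Lemma 7.** Let $\mu$ be regular, and suppose some $\sigma$ has $D(\sigma)\le q$ and $\|\sigma\|\le r$. Let $(\eta,\eta')$ be an exchangeable pair with relative entropy at most $d$ with respect to $\mu\otimes\mu$. Assume $\|(\eta-\eta')/2\|\le256r$. Then $S_1=(\eta+\eta')/2$ can be coupled with a vector $Q$ so that
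$$I(S_1;Q)\le2q+d/4,\qquad\|S_1-Q\|\le64r.$$

*Proof.* Put $Y_1=(\eta-\eta')/2$. Let $S_0,Y_0$ be the half-sum and half-difference of two independent copies of $\sigma$. Exchangeability gives $\mathbb E(Y_i|S_i)=0$.

Couple $S_0$ and $S_1$ optimally, and put $S=\frac34S_0+\frac14S_1$. Given $(S_0,S_1)$, apply Proposition 5 to the laws $Y_0|S_0$ and $Y_1|S_1$, with potential $V(s+y)+V(s-y)$ and $\lambda=1/4$. Call the resulting vector $Y$.

By the entropy chain rule and McCann's theorem for $S$, the pair $X^\pm=S\pm Y$ has relative entropy at most $2q+d/4$ with respect to $\mu\otimes\mu$. In particular,
$$I(X^+;X^-)\le2q+d/4.$$
By (W3) and Hölder's inequality, $w_Y\le w_{Y_0}^{3/4}w_{Y_1}^{1/4}$. So $\|Y\|\le4r$.

Draw $\widetilde X$ from the law $X^-|X^+$, conditionally independently of everything else, and set $Q=4\widetilde X$. Data processing gives $I(S_1;Q)\le I(X^+;X^-)$. Finally,
$$\tfrac14S_1-\widetilde X=(X^+-\widetilde X)-Y-\tfrac34S_0.$$
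Since $X^+-\widetilde X$ has the law of $2Y$, the right side has seminorm at most $13r$. ∎

**Lemma 8.** Let $\mu$ be regular, let $q,r>0$, and suppose some $\sigma$ has $D(\sigma)\le q$ and $\|\sigma\|\le r$. Every $\eta$ with $D(\eta)<\infty$ can be coupled with a vector $Q$ so that
$$I(\eta;Q)\le14q+2D(\eta),\qquad\|\eta-Q\|\le256r.$$

*Proof.* Let $I_*$ be the infimum of $I(\eta;Q)$ subject to $\|\eta-Q\|\le256r$. Rounding $\eta$ to a fine lattice shows that $I_*<\infty$.

Take an admissible $Q$ with finite information. Let $\eta,\eta'$ be conditionally independent copies given $Q$. Lemma 7 applies with $d=2D(\eta)+I(\eta;Q)$ and produces an approximation $Q_1$ of $S_1=(\eta+\eta')/2$.

Next we approximate $Y_1=(\eta-\eta')/2$. Let $\mu'$ be the law of the half-difference of two independent samples of $\mu$; it is regular. Let $Y_0$ be the half-difference of two fresh copies of $\sigma$. Relative to $\mu'$, the vectors $Y_0$ and $Y_1$ have relative entropy at most $2q$ and $d$, respectively.

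Put $Y_0,Y_1$ in random order. This gives an exchangeable pair with relative entropy at most $d+2q$, whose half-difference has seminorm at most $256r$. Apply Lemma 7 for $\mu'$, with $Y_0$ in place of $\sigma$. It gives an approximation $Q_2$ of $(Y_0+Y_1)/2$ with error at most $64r$ and information at most $4q+(d+2q)/4$.

Generate $Q_1,Q_2$ conditionally independently from their respective inputs, and put $Q'=Q_1+2Q_2$. Since $\eta=S_1+Y_1$,
$$\|\eta-Q'\|\le64r+128r+r\le256r,\qquad I(\eta;Q')\le\tfrac{13}2q+D(\eta)+\tfrac12I(\eta;Q).$$
Taking the infimum over $Q$ gives $I_*\le13q+2D(\eta)$. ∎

**Theorem 9.** Let $\mu$ be even and regular, let $p\ge1$, and put $A=10^7$. If $D(Z)\le p$ and $D(\eta)\le p$, there is $\xi$ such that
$$\mathbb E\xi=\mathbb E\eta,\qquad D(\xi)\le Ap,\qquad w_\xi\le Aw_Z,\qquad w_{-\xi}\le Aw_Z.$$

*Proof.* Put $m=130$ and $r=300m$. Define
$$\phi=\inf\{D(\sigma):\|\sigma\|\le r\},\qquad q=\phi+p.$$
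The uniform law on a small ball shows that $\phi<\infty$. Lemma 8, Corollary 6(b) and (W2) give the following statement.

> $(*)$ For every $\eta'$ with $D(\eta')<\infty$ there is $\xi$ with the same mean, $D(\xi)\le14q+3D(\eta')$, and $\|\xi\|\le256r$.

It therefore suffices to prove $\phi\le3p$. We cannot simply take $\sigma=Z$, since $w_{-Z}$ may greatly exceed $w_Z$.

Apply Lemma 8 to $Z$, obtaining $Q$. Put $M=\mathbb E(Z|Q)$. Then
$$\mathbb ED(Z|Q)\le17q,\qquad\|Z-M\|\le512r,\qquad w_M\le w_Z.$$
Take $m$ independent copies $(Z_i,Q_i,M_i)$. Given all the $Q_i$, apply $(*)$ to the equal mixture of the laws $Z_i|Q_i$. This produces a vector
$$U=\frac1m\sum_iM_i+\zeta,\qquad\|\zeta\|\le256r,\qquad\mathbb ED(U|Q_1,\dots,Q_m)\le65q.$$

The $Z_i$ are independent, so $\sum_iI(Z_i;U)\le I(Z_1,\dots,Z_m;U)\le65q$. We may thus assume $I(Z_1;U)\le q/2$. Moreover,
$$mU-Z_1=m\zeta-(Z_1-M_1)+\sum_{i>1}M_i,$$
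and this vector has width at most $300mr\,w_Z=r^2w_Z$.

Apply Corollary 6(b) to $(Z_1,U)$. Given $U$, the vectors $-Z_1$ and $mU-Z_1$ have the same width. So (W2) yields $\xi'$ with
$$D(\xi')\le p+q/2,\qquad w_{\xi'}\le w_Z,\qquad w_{-\xi'}\le r^2w_Z.$$
Since $\mu$ is even, $D(-\xi')=D(\xi')$. Corollary 6(a), applied to $\xi'$ and $-\xi'$, gives $\sigma$ with $\|\sigma\|\le r$ and $D(\sigma)\le p+q/2$. Hence $\phi\le p+(\phi+p)/2$, that is, $\phi\le3p$. ∎

The set $\{\mathbb E\eta:D(\eta)\le p\}$ is compact and convex. Conditioning on half-spaces and using (2) shows that it contains $c\mathcal Z_p$. **So the mean in Theorem 9 can be any point of $c\mathcal Z_p$.**

## 6. Proof of Theorem 1

Until Step 5, assume that $X\sim\mu$ is symmetric and regular, that $T$ is finite, and that $\mathbb E\max_T|\langle t,X\rangle|\le1$. By (2), $|t|_p\le Cp$ on ${\rm conv}\,T$.

Put $L=3A+4$ and $p_k=L^k$. Choose $\ell\ge2$ with $|T|\le e^{p_\ell}$.

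### Step 1. A chain of averages

A *channel* is a Markov kernel $P(j,\cdot)$ on a finite input set. It has *size at most $a$* if there is a probability measure $m$ with $P(j,\cdot)\le am$ for all $j$.

Fix a law $\pi$ on $T$, and let $J_\ell=t\sim\pi$. We construct a finite-valued Markov chain $J_\ell\to\dots\to J_0$. Write $t_k=t_k(J_k)=\mathbb E(t|J_k)$.

Suppose $J_k$ has been constructed, with $k\ge1$. To a channel with input $J_k$ and output $W$, associate the residual
$$r_W=t_k-\mathbb E\big(\mathbb E(t_k|W)\,\big|\,J_k\big).$$
Call the channel *admissible* if its size is at most $e^{p_{k-1}}$. Let $\rho_k$ be the infimum of $\mathbb E|r_W|_{p_k}$ over admissible channels.

Finite outputs suffice for this infimum, by martingale convergence. So we can choose a finite-valued admissible output $J_{k-1}$ whose residual $r_k$ satisfies
$$\mathbb E|r_k|_{p_k}\le\rho_k+2^{-k}.\tag{9}$$
If $P_k$ is its transition matrix, then
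$$t_k(j)=r_k(j)+\sum_{j'}P_k(j,j')\,t_{k-1}(j').\tag{10}$$

We may mix channels by choosing one independently at random and including its name in the output. This preserves admissibility and averages the residuals. The residuals therefore form a convex set. By the minimax theorem there is a function $b$, with values in $\mathcal Z_{p_k}$, such that
$$\mathbb E\langle t_k-\mathbb E(t_k|W),\,b(J_k)\rangle\ge\rho_k\quad\text{for every admissible }W.\tag{11}$$

### Step 2. Every such chain has $\sum_k\rho_k\le C$

Let $g_k$ be the maximum of $\mathbb E\langle t_k,X\rangle$ over couplings of $J_k$ with $X\sim\mu$ in which every conditional law $X|J_k$ is at most $e^{p_k}\mu$. Then $0\le g_k\le1$. We claim that, for $k\ge2$,
$$\rho_k\le C\big(g_k-g_{k-2}+Ce^{-p_{k-2}/2}\big).\tag{12}$$
Since $\rho_1\le C$, summing (12) proves the assertion of this step.

Write $p=p_{k-2}$, $J=J_k$ and $F=J_{k-2}$. Let $\nu_f\le e^p\mu$ be the conditional laws in a coupling attaining $g_{k-2}$, and let $x_f$ be their means. By (2), there is a universal $\varepsilon>0$ with $\varepsilon b(j)\in c\mathcal Z_p$ for all $j$.

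**An admissible channel.** Theorem 9 provides a law $\kappa_{fj}$ with mean $\varepsilon b(j)$ and relative entropy at most $Ap$. Both it and its reflection have width at most $Aw_{\nu_f}$.

We have $\int\log_+(d\kappa_{fj}/d\mu)\,d\kappa_{fj}\le Ap+1$. By Markov's inequality, conditioning on a set of probability at least $1/2$ gives a law $\kappa'_{fj}$ with
$$\kappa'_{fj}\le2\kappa_{fj},\qquad\kappa'_{fj}\le e^{3Ap}\mu.$$
Draw $U\sim\kappa'_{FJ}$ and put $W=(F,U)$. The channel $J\to F$ has size at most $e^p$. So $J\to W$ has size at most $e^{(3A+1)p}$ and is admissible.

Let $J'$ be a conditionally independent copy of $J$ given $W$, and put $\xi=U-\varepsilon b(J)$. Since $\mathbb E\langle t_k(J)-t_k(J'),U\rangle=0$, inequality (11) gives
$$\mathbb E\langle t_k(J')-t_k(J),\xi\rangle\ge\varepsilon\rho_k.$$

**A better coupling.** Take an independent fair sign $s$. Put $\zeta=s\xi$. Let $\widetilde J=J'$ if $s=1$, and $\widetilde J=J$ otherwise. Then $(F,\widetilde J)$ has the law of $(F,J)$, and
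$$\mathbb E\langle t_k(\widetilde J),\zeta\rangle\ge\varepsilon\rho_k/2.$$

Condition on $(F,J)=(f,j)$. Let $\theta$ be a centered sample of $\kappa_{fj}$ multiplied by a fair sign. The law of $\zeta$ is at most twice that of $\theta$. So the law of $\theta$ is an equal mixture of the law of $\zeta$ and another centered law. For convex $\Phi$ it follows that
$$\mathbb E\Phi(\theta)\ge\tfrac12\big(\mathbb E\Phi(\zeta)+\Phi(0)\big)\ge\mathbb E\Phi(\zeta/2).$$
Hence, conditionally, $w_\zeta\le2Aw_{\nu_f}$.

By (W4) we can generate $X'$ from $(F,J,\zeta)$ and fresh randomness so that
$$X'|(F,J)\sim\nu_F,\qquad\mathbb E(X'|F,J,\zeta)=x_F+\frac{\zeta}{2A}.$$
Then $X'\sim\mu$. Since $\mathbb E(t_k(\widetilde J)|F)=t_{k-2}(F)$,
$$\mathbb E\langle t_k(\widetilde J),X'\rangle\ge g_{k-2}+\frac{\varepsilon\rho_k}{4A}.\tag{13}$$

**The density constraint.** Let $d_f$ be the density of $U|(F=f)$ with respect to $\mu$. The event $\{d_F(U)<e^{-p}\}$ has probability at most $e^{-p}$. Off this event, Bayes' rule gives
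$$\mathbb P(J'=j\,|\,F,U,J,s,X')\le e^{(3A+1)p}\,\mathbb P(J=j|F).$$
Also, $J$ and $X'$ are independent given $F$. So, off this event, the law of $(\widetilde J,X')$ is at most $2e^{(3A+2)p}$ times ${\rm law}(J)\otimes\mu$.

Enlarge the exceptional event to have probability exactly $e^{-p}$. On it, replace the conditional joint law of $(\widetilde J,X')$ by the product of its marginals. This preserves both overall marginals, and the new part is at most $e^p\,{\rm law}(J)\otimes\mu$. The resulting coupling is therefore allowed in the definition of $g_k$.

By Cauchy–Schwarz and (2), the modification changes the left side of (13) by at most $Ce^{-p/2}$. This proves (12).

### Step 3. From averages to all points

Define $c_0(j)=|t_0(j)|_1$ and
$$c_k(j)=|r_k(j)|_{p_k}+\sum_{j'}P_k(j,j')\,c_{k-1}(j').$$
Always $0\le c_k\le Cp_k$. By (9) and Step 2, $\int c_\ell\,d\pi\le C$.

Restrict attention to $\pi=\frac12\alpha+\frac12{\rm Unif}(T)$, where $\alpha$ ranges over all laws on $T$. We claim that the chain can be chosen with fixed finite state spaces, all states having positive probability, and with transition matrices continuous in $\alpha$.

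Suppose this has been done down to $J_k$. A small change in $\alpha$ multiplies all probabilities of $J_k$ by factors close to $1$. The same then holds for posterior probabilities, uniformly over channels. So the functions $\alpha\mapsto\mathbb E|r_W|_{p_k}$ are equicontinuous.

Cover the simplex by finitely many open sets, on each of which one finite channel is nearly optimal. Delete unused outputs, and mix these channels by a partition of unity, perturbed slightly to make all weights positive. Convexity of the norm gives (9). This proves the claim.

Now $c_\ell(t)$ is continuous in $\alpha$. By Kakutani's fixed point theorem, some $\alpha$ is supported on the maximizers of its own function $c_\ell$. For this $\alpha$,
$$\max_Tc_\ell=\int c_\ell\,d\alpha\le2\int c_\ell\,d\pi\le C.\tag{14}$$
Fix the corresponding chain.

### Step 4. Reducing the number of states

Put $N_k=\lceil C_0e^{4p_k}\rceil$, with $C_0$ a large universal constant. Starting with $E_\ell=T$, we choose sets $E_k$ of at most $N_k$ states. We also choose nonnegative weights $\widehat P_k(j,\cdot)$ supported on $E_{k-1}$ such that, for every $j\in E_k$,
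$$\big|((\widehat P_k-P_k)t_{k-1})(j)\big|_{p_k},\qquad\big|((\widehat P_k-P_k)c_{k-1})(j)\big|,\qquad\big|(\widehat P_k1)(j)-1\big|\tag{15}$$
are all at most $2^{-k}$.

To do this, take a probability measure $m$ with $P_k(j,\cdot)\le e^{p_{k-1}}m$. Sample $N=N_{k-1}$ independent states $j_i$ from $m$, let $E_{k-1}$ be the set of sampled states, and put
$$\widehat P_k(j,\cdot)=\frac1N\sum_i\frac{P_k(j,j_i)}{m(j_i)}\,\delta_{j_i}.$$

Each quantity in (15) is the norm of an average of $N$ independent centered terms, each of norm at most $Cp_ke^{p_{k-1}}$. The space $L^{p_k}$ has type 2 with constant $C\sqrt{p_k}$. So each expectation is at most $Cp_k^{3/2}e^{p_{k-1}}/\sqrt N\le2^{-k-1}$.

By the bounded differences inequality, each bound fails with probability at most
$$\exp\big(-cC_0\,e^{2p_{k-1}}4^{-k}p_k^{-2}\big).$$
For large $C_0$ this is less than $1/(3N_k)$ for every $k$. A union bound gives the required choice.

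For $j\in E_k$, put $\widehat r_k(j)=t_k(j)-(\widehat P_kt_{k-1})(j)$, with $\widehat r_0=t_0$. List the vectors $\widehat r_k(j)/|\widehat r_k(j)|_{p_k}$ in order of increasing $k$, omitting zero residuals, and call them $s_1,s_2,\dots$. A vector from level $k$ has index $i$ with $\log(i+2)\le Cp_k$. Hence $|s_i|_{\log(i+2)}\le C$ by (2).

Let $\gamma$ be the gauge of ${\rm conv}\{\pm s_i\}$. Induction using (10) and (15) gives, for $j\in E_k$,
$$\gamma(t_k(j))\le c_k(j)+e_k,\qquad e_0=0,\quad e_k=(1+2^{-k})e_{k-1}+2^{1-k}.$$
The sequence $e_k$ is bounded. By (14), $T\subset C\,{\rm conv}\{\pm s_i\}$.

### Step 5. Removing the extra assumptions

Let $X'$ be an independent copy of $X$. Replacing the centered vector $X$ by $X-X'$ does not decrease $|\cdot|_p$, and at most doubles the expected supremum. So assume $X$ is symmetric, with expected supremum $1$.

Approximate $X$ by regular symmetric vectors $X_m$. Take increasing finite sets $T_m\subset T$ whose union is dense in $T$. Let $(s_j^m)_j$ be the sequences constructed above, padded with zeros. These vectors are bounded uniformly in $j$ and $m$. Pass to a subsequence along which $s_j^m\to s_j$ for every $j$. Then $|s_j|_{\log(j+2)}\le C$.

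If $j_m\to\infty$, every limit point of $s_{j_m}^m$ lies in $B=\{u:\sup_p|u|_p\le C\}$. Comparing support functions gives
$$T\subset\overline{\rm conv}\big(\{\pm s_j\}\cup B\big).$$
Interleave $(s_j)$ with a dense sequence in $B$. By (2), the change of indices costs only a constant factor. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** We use the tensorization idea of Liu [15], as in [8]. A centered $Y$ is dominated in the convex order by $2sY$, where $s$ is an independent fair sign. So we may assume that $Y$ is symmetric.

Let $\mathbf X,\mathbf Y\in\mathbb R^{nN}$ consist of $N$ independent copies of $X$ and $Y$. Expanding powers shows that the even moments of linear forms of $\mathbf Y$ are bounded by those of $\mathbf X$.

Let $T\subset\mathbb R^{nN}$ be finite. Apply Theorem 1 to $\mathbf X$ and $T-T$, and then apply (1) to $\mathbf Y$. Rounding exponents to even integers by (2), we obtain
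$$\mathbb E\max_T\langle t,\mathbf Y\rangle\le C\,\mathbb E\max_T\langle t,\mathbf X\rangle.$$

Fix a finitely supported $\pi$ with rational weights. For suitable $N$, let $T$ consist of all $N$-tuples with empirical measure $\pi$. After division by $N$, each maximum is the maximal correlation of $\pi$ with an empirical measure of samples. Empirical measures converge in expected $W_1$ distance, so $w_Y(\pi)\le Cw_X(\pi)$.

By continuity this holds for all $\pi$. Now apply (W4). ∎

**Proof of Theorem 3.** By approximation and (2), we may assume that $\mu$ is regular. Let $Z$ have the law $\mu(\cdot|K)$. It is centered and $D(Z)\le p$.

For $b\in c\mathcal Z_p$, Theorem 9 and (W4) give $\xi$ with $D(\xi)\le Ap$ and $\mathbb E\|\xi-b\|_K\le A$. Thus $\xi\in b+2AK$ with probability at least $1/2$. Data processing for this event yields
$$\mu(b+2AK)\ge\tfrac14e^{-2Ap}.$$
So at most $4e^{2Ap}$ of these translates are pairwise disjoint. The centers of a maximal disjoint family give a cover of $c\mathcal Z_p$ by translates of $4AK$. ∎
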